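\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}

\newcommand{\K}{\mathbb{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\trk}{\operatorname{trk}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{conj}{Conjecture}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Rem}{Remark}[section]

\title{Maximal tensor rank and local linear dependence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
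Let $R(m,n,p)$ be the greatest rank of an $m\times n\times p$ tensor over an algebraically closed field, with $m\le n\le p$. The difference $mn-R(m,n,p)$ is governed by the reflexive subspaces of operator spaces of dimension $k=mn-p$. A failure of reflexivity is a local linear dependence, and duality turns it into a space of matrices of bounded rank.

We use this to show that $mn-R(m,n,p)$ equals $\sqrt k+kn/p$ up to an absolute constant factor whenever $k>0$. This disproves the 1979 conjecture of Atkinson and Stephens that the difference is $\lceil k/2\rceil$ for $k\le m$. Their bound does hold, and is optimal, for the operator spaces that are not locally linearly dependent.

We also prove that $R(m,n,p)\sim mnp/(m+n+p)$ as $m\to\infty$, so that the maximal rank is asymptotic to the generic rank. In particular $R(n,n,n)=n^2/3+O(n^{3/2})$, whereas earlier upper bounds were about $n^2/2$. The maximal and generic ranks are also asymptotically equal for tensors of any fixed order $d\ge3$ and for the Waring rank of forms of any fixed degree $d\ge3$.
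\end{abstract}

\tableofcontents

\section{Introduction}

We work with finite-dimensional spaces over an algebraically closed field $\K$. Its characteristic is arbitrary unless we say otherwise.

\subsection{The maximal rank problem}

A tensor of the form $v_1\otimes\cdots\otimes v_d$ is called \textbf{pure}. The \textbf{rank} of a tensor is the least number of pure tensors that add up to it. We write $R(n_1,\dots,n_d)$ for the greatest rank in $\K^{n_1}\otimes\cdots\otimes\K^{n_d}$. This number is non-decreasing in each argument. The pure tensors form a variety of dimension $n_1+\cdots+n_d-d+1$, whence
\begin{equation}\label{count}
R(n_1,\dots,n_d)\ge\frac{n_1\cdots n_d}{n_1+\cdots+n_d-d+1}\cdot
\end{equation}

For $d=3$, the number $R(m,n,p)$ is the worst-case bilinear complexity of $p$ bilinear forms in $m$ and $n$ variables. Obviously $R(m,n,p)\le mn$. The rank of a \emph{generic} tensor is well understood through the work of Strassen \cite{Strassen} and Lickteig \cite{Lickteig}: it is close to the right-hand side of \eqref{count}. Much less is known about the maximal rank. It was determined for $m=2$ by Grigoriev and by Ja'Ja' \cite{JaJa}, and it is known in some other special formats; see \cite{BCS} and the survey \cite{BFZ}. We consider two questions.

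\begin{enumerate}[(1)]
\item \emph{How many of the $mn$ obvious multiplications can always be saved?} For $0\le p\le mn$, set
$$\Delta(m,n,p):=mn-R(m,n,p).$$
Atkinson and Stephens \cite{AS} proved that, for $k\le m\le n$, the number $\Delta(m,n,mn-k)$ depends only on $k$ and is at most $\lceil k/2\rceil$. They conjectured that
\begin{equation}\label{ASconj}
\Delta(m,n,mn-k)=\lceil k/2\rceil\qquad(k\le m\le n).
\end{equation}
To our knowledge, this has been confirmed only for $k\le4$ (see \cite{AL83,BFZ}).

\item \emph{Is the maximal rank asymptotic to the generic rank?} The generic rank of an $n\times n\times n$ tensor is about $n^2/3$. The best upper bounds for $R(n,n,n)$ that we know of are those of Atkinson and Stephens \cite{AS} and of Atkinson and Lloyd \cite{AL80}, which are $n^2/2+O(n)$. For tensors of any order and for the Waring rank, Blekherman and Teitler \cite{BT} proved that the maximal rank is at most twice the generic one. The refinements in \cite{BHMT} keep the factor $2$.
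\end{enumerate}

\subsection{Reflexivity and the duality argument}

Let $\calS$ be an \textbf{operator space}, that is, a linear subspace of some $\calL(U,V)$. For $x\in U$, put $\calS x:=\{f(x)\mid f\in\calS\}$. The \textbf{transitive rank} $\trk\calS$ is the greatest dimension of these spaces. One calls $\calS$ \textbf{locally linearly dependent} (LLD) if $\trk\calS<\dim\calS$.

Each $x\in U$ defines an operator $\widehat x:f\in\calS\mapsto f(x)\in V$, and these operators form the \textbf{dual operator space} $\widehat\calS$. The greatest rank in $\widehat\calS$ is $\trk\calS$. Thus, a local linear dependence in $\calS$ is a rank bound in $\widehat\calS$, to which the theory of Flanders \cite{Flanders} and Atkinson \cite{Atkinson} applies. This is the method of de Seguins Pazzis \cite{dSP1,dSP2}, and we shall carry it over to tensor rank.

The space $\calS$ is \textbf{reflexive} if it contains every $g\in\calL(U,V)$ such that $g(x)\in\calS x$ for all $x\in U$. If such a $g$ lies outside $\calS$, then $\calS\oplus\K g$ is LLD. This link is classical \cite{Larson,MS}.

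\begin{Def}
We denote by $\rho(\calS)$ the greatest dimension of a reflexive linear subspace of $\calS$.
\end{Def}

We shall see in Lemma \ref{dictionary} that $\Delta(m,n,mn-k)$ is the least value of $\rho$ on the $k$-dimensional subspaces of $\calL(\K^m,\K^n)$. So \eqref{ASconj} is a statement about reflexive subspaces.

\subsection{Main results}

The first theorem shows that the conjectured bound becomes true when the dimension is replaced with the transitive rank.

\begin{theo}[Reflexive subspace theorem]\label{reflexivetheo}
Every operator space $\calS$ satisfies
$$\rho(\calS)\ge\Bigl\lceil\frac{\trk\calS}{2}\Bigr\rceil .$$
For every $t\ge1$, equality holds for some space with $\dim\calS=\trk\calS=t$.
\end{theo}

Hence only LLD spaces can violate \eqref{ASconj}. It turns out that they do. The next theorem answers Question (1) in all formats, up to a constant factor.

\begin{theo}[Order of magnitude of the saving]\label{savingtheo}
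Let $m\le n\le p<mn$, and set $k:=mn-p$. Then
$$\frac1{26}\Bigl(\sqrt k+\frac{kn}p\Bigr)\le mn-R(m,n,p)\le9\Bigl(\sqrt k+\frac{kn}p\Bigr).$$
\end{theo}

\begin{theo}[The Atkinson--Stephens range]\label{AStheo}
If $1\le k\le m\le n$, then
$$\tfrac12\sqrt k\le\Delta(m,n,mn-k)<3\sqrt{3k}.$$
Conjecture \eqref{ASconj} is false for $k=57$ and for every $k\ge108$.
\end{theo}

Question (2) has a positive answer.

\begin{theo}[Asymptotic value of the maximal rank]\label{asymptotictheo}
\leavevmode
\begin{enumerate}[(a)]
\item For $m\le n\le p$, with an absolute implied constant,
$$R(m,n,p)=\bigl(1+O(m^{-1/3})\bigr)\frac{mnp}{m+n+p}\cdot$$
\item For tensors of a fixed order $d\ge3$,
$$R(n,\dots,n)=\bigl(1+O(n^{-1/2})\bigr)\frac{n^{d-1}}d\cdot$$
\end{enumerate}
\end{theo}

The \textbf{Waring rank} of a form of degree $d$ is the least number of $d$-th powers of linear forms that add up to it.

\begin{theo}[Maximal Waring rank]\label{waringtheo}
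Assume that $\K$ has characteristic $0$, and fix $d\ge3$. The greatest Waring rank of a form of degree $d$ in $n$ variables is
$$\bigl(1+O(n^{-1/5})\bigr)\,\frac1n\binom{n+d-1}d.$$
\end{theo}

The smallest dimension has to grow in Theorem \ref{asymptotictheo}(a), since $R(2,n,n)=\lfloor3n/2\rfloor$ while the generic rank in that format is $n$.

The duality argument drives the proof of Theorem \ref{reflexivetheo}, and through it the lower bounds in Theorems \ref{savingtheo} and \ref{AStheo}. When $\dim U=2$, Theorem \ref{reflexivetheo} is contained in the Grigoriev--Ja'Ja' theory of pencils, and reducing to pencils is also the method of \cite{AS,AL80}. Theorems \ref{asymptotictheo} and \ref{waringtheo} rest mainly on two other ideas: the scaling argument of Blekherman and Teitler, and a spanning lemma of Blomenhofer and Casarotti \cite{BC} that goes back to \AA dlandsvik \cite{Adlandsvik}. What we add there is a way to make pure tensors cancel while losing almost none of the span of their tangent spaces.

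\subsection{Structure of the article}

Section \ref{prelim} gathers the known lemmas that we need on operator spaces. Theorem \ref{reflexivetheo} is proved in Section \ref{reflexivesection}, and Theorems \ref{savingtheo} and \ref{AStheo} are derived in Section \ref{savingsection}. Section \ref{asymptoticsection} contains the proofs of Theorems \ref{asymptotictheo} and \ref{waringtheo}.

\section{Preliminary results on operator spaces}\label{prelim}

\subsection{The Flanders--Atkinson lemma}

We quote the following result for our infinite field $\K$; see \cite{Flanders,Atkinson} or \cite[Lemma 2.3]{dSP1}.

\begin{lemme}[Flanders--Atkinson lemma]\label{FA}
Let $r\ge1$. Consider two matrices with the same block sizes,
$$\begin{bmatrix}I_r&0\\0&0\end{bmatrix}\quad\text{and}\quad\begin{bmatrix}A&C\\B&D\end{bmatrix},$$
all of whose linear combinations have rank at most $r$. Then $D=0$, and $BA^jC=0$ for every $j\ge0$.
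\end{lemme}

\subsection{From tensors to reflexive spaces}

We identify $U\otimes V^\star$ with the dual of $\calL(U,V)$ through $\langle f,x\otimes\varphi\rangle=\varphi(f(x))$. A pure tensor $x\otimes\varphi$ lies in $\calS^\perp$ exactly when $\varphi$ vanishes on $\calS x$. So an operator $g$ is orthogonal to all the pure tensors of $\calS^\perp$ if and only if $g(x)\in\calS x$ for all $x$. This gives the familiar criterion (see \cite{Azoff}):
\begin{equation}\label{criterion}
\calS\text{ is reflexive}\iff\calS^\perp\text{ is spanned by pure tensors.}
\end{equation}
In particular, the transposed space $\calS^T\subset\calL(V^\star,U^\star)$ satisfies $\rho(\calS^T)=\rho(\calS)$.

\begin{lemme}\label{dictionary}
Let $\dim U=m$, $\dim V=n$ and $0\le k\le mn$. Then
$$\Delta(m,n,mn-k)=\min\bigl\{\rho(\calS)\mid\calS\subset\calL(U,V),\ \dim\calS=k\bigr\}.$$
\end{lemme}

\begin{proof}
Set $p:=mn-k$. The $p$ slices of a tensor of $U\otimes V^\star\otimes\K^p$ span a subspace $\calW$ of $U\otimes V^\star$, and every subspace of dimension at most $p$ arises in this way. The rank of the tensor is the least number of pure tensors whose span contains $\calW$. By \eqref{criterion}, this number is $mn-\rho(\calW^\perp)$. As $\rho$ is non-decreasing under inclusion, its minimum over the spaces of dimension at least $k$ is attained in dimension $k$.
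\end{proof}

\begin{lemme}[Block lemma]\label{blocks}
Let $U=\bigoplus_iU_i$ and $V=\bigoplus_jV_j$, and let $\calS_{i,j}$ be a subspace of $\calL(U_i,V_j)$ for all $i,j$. The subspace $\bigoplus_{i,j}\calS_{i,j}$ of $\calL(U,V)$ is reflexive if and only if every $\calS_{i,j}$ is reflexive.
\end{lemme}

\begin{proof}
The orthogonal of the sum is the direct sum of the spaces $\calS_{i,j}^\perp\subset U_i\otimes V_j^\star$. The projection onto a block maps pure tensors to pure tensors. Now apply \eqref{criterion}.
\end{proof}

The zero space is reflexive. Hence bordering the matrices of a space with zero rows and columns does not change $\rho$.

\subsection{Dimension versus transitive rank}

The second inequality below is due to Bri\"et, Christandl, Leigh, Shpilka and Zuiddam \cite{BCLSZ}. We give a short proof by duality.

\begin{lemme}\label{product}
For every subspace $\calS$ of $\calL(U,V)$,
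$$\dim\calS\le(\dim U)(\trk\calS)\quad\text{and}\quad\dim\calS\le(\trk\calS)(\trk\calS^T).$$
\end{lemme}

\begin{proof}
The first inequality follows by evaluating on a basis of $U$.

For the second one, assume that $\calS\ne\{0\}$ and choose $x$ with $\dim\calS x=t:=\trk\calS$. Then $\widehat x$ has maximal rank in $\widehat\calS$. By the identity $D=0$ of Lemma \ref{FA}, every $\widehat y$ maps $\Ker\widehat x$ into $\im\widehat x$. In other words, if $f\in\calS$ and $f(x)=0$, then $\im f\subset\calS x$.

Choose $\varphi_1,\dots,\varphi_t\in V^\star$ that restrict to a basis of $(\calS x)^\star$. If $f\in\calS$ satisfies $\varphi_i\circ f=0$ for all $i$, then $f(x)=0$, so $\im f\subset\calS x$, and hence $f=0$. Thus $\calS$ embeds into $\prod_{i=1}^t\calS^T\varphi_i$.
\end{proof}

\section{Reflexive subspaces of an operator space}\label{reflexivesection}

We show that a non-reflexive subspace must contain a Jordan chain, and then that a general subspace of half the dimension contains none.

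\subsection{The obstruction to reflexivity}

\begin{Def}
Let $H\subset V_1\subset V$ be vector spaces and $L:V_1\to V$ be a linear map. An \textbf{$L$-chain in $H$} is a pair $(w,v)\in H^2$ such that $v\ne0$ and, for some $\lambda\in\K$,
$$(L-\lambda)w=v\quad\text{and}\quad(L-\lambda)v=0.$$
\end{Def}

The two vectors of a chain are linearly independent.

Let $\calS\subset\calL(U,V)$, and assume that $\widehat x$ is injective for some $x\in U$. Put $V_1:=\calS x$. For $y\in U$ and for a subspace $H$ of $V_1$, define
$$L_y:=\widehat y\circ\widehat x^{\,-1}:V_1\to V\quad\text{and}\quad\calS_H:=\{f\in\calS\mid f(x)\in H\}.$$
Thus $\dim\calS_H=\dim H$, and $\calS_H(y-\lambda x)=(L_y-\lambda)H$ for all $\lambda\in\K$.

\begin{prop}\label{obstruction}
Let $(y_1,\dots,y_m)$ be a basis of $U$. If $\calS_H$ is not reflexive, then $H$ contains an $L_{y_i}$-chain for some $i$.
\end{prop}

\begin{proof}
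Set $h:=\dim H$, which is positive. Choose $g\notin\calS_H$ such that $g(z)\in\calS_Hz$ for all $z\in U$. After subtracting an element of $\calS_H$, we may assume that $g(x)=0$. Choose $y$ among the $y_i$ with $v_0:=g(y)\ne0$, and write $L:=L_y$.

The space $\calT:=\calS_H\oplus\K g$ is LLD, so every operator of $\widehat\calT$ has rank at most $h$. Identify $\calS_H$ with $H$ through $\widehat x$, and split $V=H\oplus H'$. The operators of $\widehat\calT$ attached to $x$ and $y$ are then
$$\begin{bmatrix}I_h&0\\0&0\end{bmatrix}\quad\text{and}\quad\begin{bmatrix}A&C\\B&D\end{bmatrix},\qquad\text{where }L_{|H}=\begin{bmatrix}A\\B\end{bmatrix}\text{ and }v_0=\begin{bmatrix}C\\D\end{bmatrix}.$$
Lemma \ref{FA} gives $D=0$ and $BA^jC=0$ for all $j$. By induction, $L^jv_0$ is defined and lies in $H$ for all $j\ge0$. These vectors span a non-zero $L$-stable subspace $Z$ of $H$.

Let $\lambda\in\K$. We claim that $Z\subset(L-\lambda)H$. First, $v_0=g(y-\lambda x)$ belongs to $(L-\lambda)H$. Next, if $v\in Z$ and $v=(L-\lambda)w$ with $w\in H$, then
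$$Lv=(L-\lambda)(v+\lambda w)\in(L-\lambda)H.$$
The claim follows by induction on $j$.

Finally, take an eigenvector $v\in Z$ of $L$, with eigenvalue $\lambda$. The claim provides $w\in H$ with $(L-\lambda)w=v$, and $(w,v)$ is a chain.
\end{proof}

\subsection{Subspaces without a chain}

\begin{lemme}\label{nochain}
Let $V_1\subset V$ have dimension $t\ge1$, let $L:V_1\to V$ be linear, and set $h:=\lceil t/2\rceil$. The $h$-dimensional subspaces of $V_1$ that contain an $L$-chain lie in a proper closed subset of the Grassmannian $\Gr(h,V_1)$.
\end{lemme}

\begin{proof}
If $h=1$, there is no such subspace. Assume that $h\ge2$. As $L$ has at most $t$ eigenvalues, it suffices to consider the chains that belong to one scalar $\lambda$. Write $N:=L-\lambda$ and
$$P:=\{w\in V_1\mid Nw\in V_1,\ N^2w=0\}.$$
Consider the incidence variety
$$I:=\bigl\{(w,H)\in P\times\Gr(h,V_1)\mid Nw\ne0,\ w\in H,\ Nw\in H\bigr\}.$$
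For a given $w$, the space $H$ must contain a given plane, which is a condition of codimension $2(t-h)$. Therefore
$$\dim I\le t+\dim\Gr(h,V_1)-2(t-h).$$
If $(w,H)\in I$, then $(\alpha w+\beta Nw,H)\in I$ for all $\alpha\ne0$ and all $\beta$. So the non-empty fibres of the projection $I\to\Gr(h,V_1)$ have dimension at least $2$. The image of that projection thus has dimension at most $\dim\Gr(h,V_1)+2h-t-2$, and $2h-t-2<0$.
\end{proof}

\subsection{Proof of the reflexive subspace theorem}

Let $t:=\trk\calS$, which we may assume positive. Choose $x$ with $\dim\calS x=t$. Replacing $\calS$ with a complement of $\Ker\widehat x$, we may assume that $\widehat x$ is injective. Fix a basis $(y_1,\dots,y_m)$ of $U$. The Grassmannian is irreducible, so Lemma \ref{nochain} yields a subspace $H$ of $\calS x$, of dimension $\lceil t/2\rceil$, that contains no $L_{y_i}$-chain for any $i$. By Proposition \ref{obstruction}, the space $\calS_H$ is reflexive. This proves the inequality.

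For the equality case we use the classical extremal pencil. Let $N$ be an endomorphism of $V:=\K^t$ with $N^2=0$ and with rank $\lfloor t/2\rfloor$. Let $U$ have basis $(x,y)$, and let $\calS$ consist of the operators $f$ such that $f(y)=Nf(x)$. Then $\dim\calS=\trk\calS=t$, and the subspaces of $\calS$ are the spaces $\calS_H$ with $H\subset V$.

Suppose that $\dim H>\lceil t/2\rceil=\dim\Ker N$. The subspaces $NH$ and $H\cap\Ker N$ of $\Ker N$ have dimensions that add up to $\dim H$, so they share a non-zero vector $v$. Then $v\in(\alpha+\beta N)H$ for all $(\alpha,\beta)\ne(0,0)$. The operator $g:\alpha x+\beta y\mapsto\beta v$ therefore satisfies $g(z)\in\calS_Hz$ for all $z$, although $g\notin\calS$. Hence $\calS_H$ is not reflexive, and $\rho(\calS)=\lceil t/2\rceil$. \qed

\medskip
Applying the theorem to $\calS$ and to $\calS^T$, and using Lemma \ref{product}, we obtain:

\begin{cor}\label{rhobound}
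Every $k$-dimensional subspace $\calS$ of $\calL(\K^m,\K^n)$ satisfies
$$\rho(\calS)\ge\frac12\max\Bigl(\sqrt k,\frac km\Bigr).$$
\end{cor}

\section{On the number of multiplications that can be saved}\label{savingsection}

\subsection{An upper bound}

The spaces with no large reflexive subspace come from generic tensors in a smaller format.

\begin{prop}\label{upper}
Let $a\le m$, $b\le n$ and $1\le k<ab$. Then
$$\Delta(m,n,mn-k)\le\frac{ab\,(a+b-2)}{ab-k+a+b-2}\cdot$$
If $ab\ge3k$, the right-hand side is at most $\frac32(a+b-2)$.
\end{prop}

\begin{proof}
Inequality \eqref{count}, in the format $(a,b,ab-k)$, shows that $\Delta(a,b,ab-k)$ is at most the stated fraction. By Lemma \ref{dictionary}, some $k$-dimensional subspace $\calS$ of $\calL(\K^a,\K^b)$ has $\rho(\calS)=\Delta(a,b,ab-k)$. Border it with zeros to obtain a subspace of $\calL(\K^m,\K^n)$, and apply Lemmas \ref{blocks} and \ref{dictionary}. If $ab\ge3k$, the denominator is at least $2ab/3$.
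\end{proof}

\subsection{The Atkinson--Stephens range}

\begin{proof}[Proof of Theorem \ref{AStheo}]
Write $\Delta:=\Delta(m,n,mn-k)$. The lower bound follows from Lemma \ref{dictionary} and Corollary \ref{rhobound}.

If $k\le2$, the upper bound holds because $\Delta\le k$. If $k\ge3$, take $a=b=\lceil\sqrt{3k}\rceil$, which is at most $k$. Proposition \ref{upper} gives $\Delta\le3(a-1)<3\sqrt{3k}$.

For $k\ge108$ we have $3\sqrt{3k}\le k/2$, so \eqref{ASconj} fails. For $k=57$, take $a=b=11$. Then $\Delta\le2420/84<29=\lceil57/2\rceil$.
\end{proof}

\subsection{Arbitrary formats}

\begin{proof}[Proof of Theorem \ref{savingtheo}]
Write $\Delta:=\Delta(m,n,p)$.

\medskip\noindent\textbf{The lower bound.}
Let $\calS\subset\calL(\K^m,\K^n)$ have dimension $k$, and hence codimension $p$. We know that $\rho(\calS)\ge\frac12\sqrt k$. Let us prove that
\begin{equation}\label{secondterm}
\rho(\calS)\ge\frac{kn}{24p}\cdot
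\end{equation}
If $2p>mn$, then Corollary \ref{rhobound} gives $\rho(\calS)\ge k/(2m)\ge kn/(4p)$.

Assume now that $2p\le mn$, and put $b:=\lceil2p/n\rceil$. Then $b\le m$, and $b\le3p/n$ because $p\ge n$. Split $\K^m=U_1\oplus\cdots\oplus U_s\oplus U'$, where each $U_i$ has dimension $b$ and
$$s:=\Bigl\lfloor\frac mb\Bigr\rfloor\ge\frac m{2b}\ge\frac{mn}{6p}\cdot$$
The intersection of $\calS$ with the block $\calL(U_i,\K^n)$ has dimension at least $bn-p\ge bn/2$. By Corollary \ref{rhobound}, it contains a reflexive space of dimension at least $n/4$. The sum of these $s$ spaces is reflexive by Lemma \ref{blocks}. So $\rho(\calS)\ge mn^2/(24p)$, which implies \eqref{secondterm}.

Adding the inequalities $2\rho(\calS)\ge\sqrt k$ and $24\rho(\calS)\ge kn/p$, and using Lemma \ref{dictionary}, we obtain the lower bound.

\medskip\noindent\textbf{The upper bound.}
We apply Proposition \ref{upper} in three cases.
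\begin{itemize}
\item If $3k\ge mn$, take $(a,b)=(m,n)$. Then $\Delta\le2mn^2/p\le6kn/p$.
\item If $3k\le m^2$, take $a=b=\lceil\sqrt{3k}\rceil\le m$. Then $\Delta<3\sqrt{3k}$.
\item If $m^2<3k<mn$, take $a=m$ and $b=\lceil3k/m\rceil$, so that $m\le b\le n$. Then $\Delta\le3(b-1)<9k/m\le9kn/p$. \qedhere
\end{itemize}
\end{proof}

\section{The maximal rank versus the generic rank}\label{asymptoticsection}

When $p$ is much larger than $n$, the maximal rank is close to $mn$, and Theorem \ref{savingtheo} measures the difference. We now turn to more balanced formats. We shall look for pure tensors whose sum is zero and whose tangent spaces span the whole space.

\subsection{The regular zero lemma}

\begin{lemme}[Regular zero lemma]\label{regular}
Let $\Phi:E'\to E$ be a homogeneous polynomial map of positive degree between vector spaces. Assume that $\Phi(z)=0$ for some $z$ at which the differential of $\Phi$ is surjective. Then $\Phi$ is surjective.
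\end{lemme}

\begin{proof}
The map $\Phi$ is smooth on a Zariski neighbourhood of $z$, and smooth morphisms are open. So its image contains a Zariski neighbourhood of $0$. That neighbourhood contains a non-zero multiple of every non-zero vector. As $\Phi$ is homogeneous and $\K$ is algebraically closed, the image of $\Phi$ is stable under multiplication by scalars.
\end{proof}

For non-zero vectors $v_j\in E_j$, the \textbf{tangent space} at $v_1\otimes\cdots\otimes v_d$ is
$$\sum_{j=1}^dv_1\otimes\cdots\otimes v_{j-1}\otimes E_j\otimes v_{j+1}\otimes\cdots\otimes v_d.$$
Apply Lemma \ref{regular} to the map that forms the sum of $s$ pure tensors from their factors. We find that
\begin{quote}
\emph{if $s$ pure tensors add up to zero and their tangent spaces span $E_1\otimes\cdots\otimes E_d$, then every tensor has rank at most $s$.}
\end{quote}
Taking generic pure tensors together with their opposites gives back the factor $2$ of \cite{BT} in characteristic $0$. In that configuration, half of the tangent spaces are redundant. We shall use larger cancelling groups, in which the redundant proportion tends to zero.

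\subsection{The spanning lemma}

The following lemma and its proof are in essence those of Blomenhofer and Casarotti \cite{BC}. We need it for an arbitrary subspace, so we give the details.

\begin{lemme}[Spanning lemma]\label{spanning}
Let $E$ be an irreducible rational representation of a connected algebraic group $G$, with $\dim E=D$. Let $F\subset E$ be a subspace of dimension $\delta\ge1$. Then $E$ is the sum of at most $D/\delta+\delta$ translates of $F$.
\end{lemme}

\begin{proof}
For $\gamma=(g_1,\dots,g_s)\in G^s$, put $F_\gamma:=\sum_ig_iF$, and let $d_s$ be the greatest dimension of such a space. By translation, $d_{s+1}$ is also the greatest dimension of $F+F_\gamma$ for $\gamma\in G^s$. Both maxima are attained on a dense open subset $\Omega_s$ of $G^s$. On that subset, $F\cap F_\gamma$ has dimension
$$\kappa_s:=\delta+d_s-d_{s+1}.$$
It follows that $0=\kappa_0\le\kappa_1\le\cdots\le\delta$.

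\emph{We claim that $\kappa_{s+1}=\kappa_s>0$ implies $d_s=D$.} Indeed, in that case $F\cap F_\gamma$ does not change when one entry is deleted from a general $\gamma\in G^{s+1}$. Exchanging the entries one at a time, we get $F\cap F_\gamma=F\cap F_\eta$ for all $(\gamma,\eta)$ in a dense open subset of $G^s\times G^s$. Fixing a general $\eta$, we obtain a non-zero subspace $F_0$ and a dense open subset $\Omega$ of $G^s$ such that $F_0\subset F_\gamma$ for all $\gamma\in\Omega$.

Fix $\gamma\in\Omega$. For $g$ in a dense open subset of $G$, the tuple $g\gamma$ lies in $\Omega$, so that $g^{-1}F_0\subset F_\gamma$. This inclusion is a closed condition on $g$, and hence it holds for all $g\in G$. As $E$ is irreducible, $F_\gamma=E$. The claim is proved.

Let $s_0$ be the least index with $\kappa_{s_0}>0$. Then $d_{s_0}=s_0\delta$, so $s_0\le D/\delta$. The $\delta+1$ integers $\kappa_{s_0},\dots,\kappa_{s_0+\delta}$ lie between $1$ and $\delta$, so two consecutive ones are equal. The claim gives $d_s=D$ for some $s<s_0+\delta$.
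\end{proof}

Denote by $\tau(a_1,\dots,a_d)$ the least number of tangent spaces that span $\K^{a_1}\otimes\cdots\otimes\K^{a_d}$. These spaces are permuted transitively by $\prod_j\GL_{a_j}(\K)$, which acts irreducibly on the tensor product. Therefore
\begin{equation}\label{taubound}
\tau(a_1,\dots,a_d)\le\frac{a_1\cdots a_d}N+N,\quad\text{where }N:=a_1+\cdots+a_d-d+1.
\end{equation}

\subsection{An economical cancellation}

We write one tensor in two ways. It is the multiplication of the algebra $\K^q$. For $d=3$, the useful property of this tensor is that neither the associated operator space nor its dual is LLD.

\begin{lemme}\label{cancellation}
Let $d\ge3$ and $q\ge1$. There are $q^{d-1}+q$ pure tensors $v_{i,1}\otimes\cdots\otimes v_{i,d}$ in $(\K^q)^{\otimes d}$ that add up to zero and such that, for each $j$, the tensors $\bigotimes_{l\ne j}v_{i,l}$ span $(\K^q)^{\otimes(d-1)}$.
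\end{lemme}

\begin{proof}
Equip $\K^q$ with the coordinatewise product. Let $(e_i)$ be its standard basis, and let $(u_i)$ be a basis made of invertible elements, which exists because $\K$ is infinite. Denote the dual bases with stars. Expanding the product of $d-1$ elements in each of the two bases, we find
$$\sum_{i_1,\dots,i_{d-1}}u_{i_1}^\star\otimes\cdots\otimes u_{i_{d-1}}^\star\otimes(u_{i_1}\cdots u_{i_{d-1}})-\sum_{i=1}^qe_i^\star\otimes\cdots\otimes e_i^\star\otimes e_i=0.$$
The first sum alone has the spanning property. This is clear for $j=d$. For $j<d$, fix all the indices except $i_j$. Then $u_{i_1}\cdots u_{i_{d-1}}$ runs over a basis of $\K^q$, since the other factors are invertible.
\end{proof}

\begin{prop}\label{inflation}
For $d\ge3$ and all positive integers $q,a_1,\dots,a_d$,
$$R(qa_1,\dots,qa_d)\le(q^{d-1}+q)\,\tau(a_1,\dots,a_d).$$
\end{prop}

\begin{proof}
Put $A_j:=\K^{a_j}$ and $E_j:=A_j\otimes\K^q$, and identify
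$$E_1\otimes\cdots\otimes E_d=(A_1\otimes\cdots\otimes A_d)\otimes(\K^q)^{\otimes d}.$$
Let $x_1\otimes\cdots\otimes x_d$ be a non-zero pure tensor of $A_1\otimes\cdots\otimes A_d$, with tangent space $F$. With the vectors of Lemma \ref{cancellation}, form the $q^{d-1}+q$ pure tensors
$$(x_1\otimes v_{i,1})\otimes\cdots\otimes(x_d\otimes v_{i,d}).$$
They add up to zero. By the spanning property, the $j$-th summands of their tangent spaces together span
$$(x_1\otimes\cdots\otimes A_j\otimes\cdots\otimes x_d)\otimes(\K^q)^{\otimes d}.$$
So their tangent spaces span $F\otimes(\K^q)^{\otimes d}$.

Do this for $\tau(a_1,\dots,a_d)$ pure tensors whose tangent spaces span $A_1\otimes\cdots\otimes A_d$. The resulting family has sum zero, and its tangent spaces span $E_1\otimes\cdots\otimes E_d$. Lemma \ref{regular} concludes the proof.
\end{proof}

\begin{Rem}
Over $\mathbb C$, Terracini's lemma shows that $\tau$ is the generic rank, and $\tau(5,5,5)=10$ by \cite{Lickteig}. Taking $q=4$, we get $R(20,20,20)\le200$. This is already below $n(n+1)/2=210$.
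\end{Rem}

\subsection{Proof of the asymptotic formulas for tensors}

\begin{proof}[Proof of Theorem \ref{asymptotictheo}]
In both parts, \eqref{count} shows that the main term is a lower bound.

\medskip\noindent\textbf{Part (a).}
Set $X:=mnp/(m+n+p)$. As $R(m,n,p)\le mn\le3X$, we may assume that $m$ is large. If $p\ge m^{1/3}n$, then
$$R(m,n,p)\le mn=X\Bigl(1+\frac{m+n}p\Bigr)\le X\bigl(1+2m^{-1/3}\bigr).$$
Assume that $p<m^{1/3}n$. Put
$$q:=\lceil m^{1/3}\rceil,\quad a:=\lceil m/q\rceil,\quad b:=\lceil n/q\rceil,\quad c:=\lceil p/q\rceil,\quad N:=a+b+c-2.$$
The numbers $qa$, $qb$, $qc$ and $qN$ are equal to $m$, $n$, $p$ and $m+n+p$, respectively, up to factors $1+O(q/m)$. Proposition \ref{inflation} and inequality \eqref{taubound} give
$$R(m,n,p)\le\Bigl(1+\frac1q\Bigr)\frac{(qa)(qb)(qc)}{qN}+(q+1)\,qN.$$
The first term is $X\bigl(1+O(m^{-1/3})\bigr)$. The second is $O(qp)=O(m^{2/3}n)$, which is $O(m^{-1/3}X)$ because $X\ge mn/3$.

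\medskip\noindent\textbf{Part (b).}
Take $q=a_1=\cdots=a_d=\lceil\sqrt n\rceil$, so that $n\le q^2=n\bigl(1+O(n^{-1/2})\bigr)$. With $N=dq-d+1$, and since $d\ge3$, we obtain
$$R(n,\dots,n)\le(q^{d-1}+q)\Bigl(\frac{q^d}N+N\Bigr)=\frac{q^{2d-2}}d\Bigl(1+O\Bigl(\frac1q\Bigr)\Bigr).\qedhere$$
\end{proof}

\subsection{The symmetric case}

Here the cancellation comes from a finite difference identity.

\begin{proof}[Proof of Theorem \ref{waringtheo}]
Let $E$ be the space of forms of degree $d$ in $n$ variables, and put $D:=\dim E=\binom{n+d-1}d$. Counting parameters shows that some form has rank at least $D/n$.

For the upper bound, set $e:=\lfloor d/2\rfloor+1$ and $q:=\lfloor n^{1/5}\rfloor$. Note that $2e>d$ and $e\le d-1$. We take $n$ so large that $q\ge2$ and $n>eq+1$. Single out $eq+1$ of the variables, and name them $w$ and $u_{j,i}$, for $1\le j\le e$ and $1\le i\le q$. Put
$$u_{j,0}:=0,\qquad u_{j,q+1}:=u_{j,1}+\cdots+u_{j,q},$$
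$$\lambda_0:=q-1,\qquad\lambda_1=\cdots=\lambda_q:=-1,\qquad\lambda_{q+1}:=1.$$
Then
\begin{equation}\label{affine}
\sum_{i=0}^{q+1}\lambda_i=0\quad\text{and}\quad\sum_{i=0}^{q+1}\lambda_iu_{j,i}=0\quad\text{for all }j.
\end{equation}
For $I=(i_1,\dots,i_e)\in\{0,\dots,q+1\}^e$, define
$$\ell_I:=w+u_{1,i_1}+\cdots+u_{e,i_e}\quad\text{and}\quad\lambda_I:=\lambda_{i_1}\cdots\lambda_{i_e}\ne0.$$
There are $s:=(q+2)^e$ such tuples.

Expand $\ell_I^d$ by the multinomial formula. Since $2e>d$, in each term one of the $e$ summands $u_{j,i_j}$ has exponent $0$ or $1$. Summing first over the corresponding index and using \eqref{affine}, we find
\begin{equation}\label{waringzero}
\sum_I\lambda_I\ell_I^d=0.
\end{equation}

Let $F$ be the span of the products of the forms $\ell_I^{d-1}$ with all linear forms, and put $\delta:=\dim F\le ns$. For $I\in\{1,\dots,q\}^e$, the monomial $w^{d-1-e}u_{1,i_1}\cdots u_{e,i_e}$ occurs in $\ell_I^{d-1}$ and in no other $\ell_J^{d-1}$ with $J\in\{1,\dots,q\}^e$. So these $q^e$ forms are linearly independent. Multiplying them by the remaining variables, we obtain
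$$\delta\ge(n-eq-1)\,q^e.$$

In characteristic $0$, the space $E$ is irreducible under $\GL_n(\K)$. Lemma \ref{spanning} yields $g_1,\dots,g_r\in\GL_n(\K)$ with $r\le D/\delta+\delta$ and $E=\sum_\nu g_\nu F$. Consider the map
$$\Phi:(x_{\nu,I})\longmapsto\sum_{\nu,I}\lambda_I\,x_{\nu,I}^d$$
on families of $rs$ linear forms. At the point $(g_\nu\ell_I)$, it vanishes by \eqref{waringzero}, and its differential has image $\sum_\nu g_\nu F=E$. By Lemma \ref{regular}, it is surjective. Each $\lambda_I$ has a $d$-th root, so every form has Waring rank at most
$$rs\le\frac{D\,(1+2/q)^e}{n-eq-1}+ns^2.$$
The first term is $\frac Dn\bigl(1+O(n^{-1/5})\bigr)$. The second is $O(n^{1+2e/5})$. As $2e\le5d-11$ for $d\ge3$, this is $O(n^{d-1-1/5})$, and $D/n\ge n^{d-1}/d!$.
\end{proof}

\begin{Rem}
Theorems \ref{asymptotictheo} and \ref{waringtheo} also hold for real ranks, provided that signs are allowed in sums of powers. Both cancellations are defined over $\mathbb R$. The translates in Lemma \ref{spanning} can be taken real, by Zariski density. In Lemma \ref{regular}, the submersion theorem and scaling by positive numbers give surjectivity.
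\end{Rem}

Our results do not give exact values of $R(m,n,p)$. We do not know the least $k$ for which \eqref{ASconj} fails, nor whether the constant $3\sqrt3$ of Theorem \ref{AStheo} is asymptotically optimal. In the cubic format, the error term $n^{3/2}$ comes from balancing the two losses in Proposition \ref{inflation}, and we expect that it can be reduced:

\begin{conj}
One has $R(n,n,n)=n^2/3+O(n)$.
\end{conj}

\end{document}
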